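# Galois extensions of the sphere beyond the Morava stabilizer group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The telescope conjecture fails because some $T(n)$-local spectra are annihilated by the infinite cyclotomic extension of the sphere. These spectra form a Bousfield localization of the stable homotopy category, and we study its Galois theory. We construct a pro-Galois extension of its unit whose group is an extension of the Morava stabilizer group by the absolute Galois group of $\bar{\mathbb F}_p((x))$. This group contains the absolute Galois group of $\mathbb Q_p$. At height two, and at every prime, we prove that it is a quotient of the absolute Galois group of the localized sphere. The construction rests on an almost purity theorem for ring spectra, and the detection uses algebraic $K$-theory.

**Contents**

1. Introduction
2. Finite covers and complex cobordism
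3. Towers and almost modules
4. Almost purity
5. Detection at height two

## 1. Introduction

Three facts lie behind this paper: (1) every Bousfield localization of the sphere spectrum has a Galois theory, created by John Rognes [Rog08], (2) the absolute Galois group of the $K(n)$-local sphere is the extended Morava stabilizer group, and (3) the telescope conjecture is false for a Galois-theoretic reason, since an infinite cyclotomic extension of the $T(n)$-local sphere fails to be faithful [BHLS23].

By (3) there is a localization of the sphere at a spectrum that no Morava $K$-theory can see. We show that its Galois theory is far larger than the one in (2), and that it is arithmetic in nature. Rognes expressed the hope [Rog08, §5.5.3] that chromatic Galois theory at heights $n\ge2$ would capture more of the absolute Galois group $G_{\mathbb Q_p}$ than its abelianization. In this new localization we find the whole group, already at height two.

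Here is what was previously known.

**Examples 1.1.**

(a) The global sphere is separably closed [Rog08, Thm. 1.3].

(b) The $K(n)$-local separable closure of the sphere is the Lubin–Tate spectrum $E_n^{nr}$, with group $\mathbb G_n^{nr}=\mathbb S_n\rtimes\hat{\mathbb Z}$. This was conjectured by Rognes, and proved by Baker–Richter [BR08] at odd primes and by Mathew [Ma16] in general.

(c) The abelian extensions in (b) lift to the $T(n)$-local sphere [CSY24], and so do some non-abelian ones [Ke24]. Burklund, Clausen and Levy have announced that the $T(n)$-local Galois group is again $\mathbb G_n^{nr}$ (see [CGT26]).

The closed pro-$p$ subgroups of $\mathbb G_n^{nr}$ have finite rank, so $G_{\mathbb Q_p}$ is not a subquotient of any of these groups.

Fix a prime $p$. Let $S_\infty$ be the cyclotomic $\mathbb Z_p$-extension of $L_{T(n)}S$, and put
$$J=\operatorname{fib}\bigl(T(n)\to T(n)\wedge S_\infty^{h\mathbb Z}\bigr).$$
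The $J$-local category is equivalent to that of the $T(n)$-local spectra annihilated by $S_\infty$. Burklund, Hahn, Levy and Schlank proved that it is nonzero for $n\ge2$.

The group $\mathbb G_n^{nr}$ acts faithfully on the field $F=\bar{\mathbb F}_p((x))$ of Laurent series on the Honda formal group. Let $\Pi_n$ be the group of automorphisms of a separable closure $F^{sep}$ that restrict to an element of $\mathbb G_n^{nr}$ on $F$. There is an extension
$$1\to G_F\to\Pi_n\to\mathbb G_n^{nr}\to1.$$

**Theorem 1.2.** *Let $p$ be any prime and $n\ge2$.*

*(a) The group $\Pi_n$ has a natural profinite topology, and contains $G_{\mathbb Q_p}$ as a closed subgroup.*

*(b) There is a $J$-local pro-$\Pi_n$-Galois extension of $L_JS$. It consists of compatible faithful $\Pi_n/N$-Galois extensions $L_JS\to B_N$, one for each open normal subgroup $N$.*

This is proved in Sections 4.2 and 4.3. By itself it does not exclude that the extensions split. Our main theorem says that at height two they do not split at all. By a *component* of a commutative $S$-algebra we mean a point of the Stone space of its idempotents. The $J$-local Galois groupoid of [Ma16] has an automorphism group at each component of $L_JS$.

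**Theorem 1.3.** *Let $p$ be any prime and $n=2$. There is a component of $L_JS$ above which every $B_N$ has exactly one component. Hence the $J$-local absolute Galois group $G_J$ of the sphere at that component admits a continuous surjection*
$$G_J\longrightarrow\Pi_2.$$

**Corollary 1.4.** *For $n=2$, a closed subgroup of $G_J$ surjects onto $G_{\mathbb Q_p}$. The kernel of $G_J\to\mathbb G_2^{nr}$ surjects onto the absolute Galois group of $\bar{\mathbb F}_p((x))$, hence onto every finite $p$-group and every finite cyclic group.*

We do not determine all of $G_J$, and we prove surjectivity only at height two. See Question 5.4.2.

The idea is as follows. The Euler classes of the layers of a $\mathbb Z_p$-extension behave like the elements $x^{1/p^k}$ in a perfectoid valuation ring. They generate an idempotent ideal $\mathfrak m$. Cyclotomic completion is reduction modulo $\mathfrak m$, and the $J$-local category is the category of almost modules. Almost purity then predicts that finite extensions of $F$ give Galois extensions in that category.

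We borrow several ideas. The Frobenius argument in Chapter 4 is modeled on the proof of almost purity in characteristic $p$, which goes back to Faltings [GR03, §3.5], [Sc12, §5]. The embedding of $G_{\mathbb Q_p}$ comes from the field of norms of Fontaine and Wintenberger [Wi83]; compare Weinstein [We17]. The trace map into a Tate construction in Section 5.3 is Yuan's device [Yu24]. The main external input to Chapter 5 is the asymptotic constancy theorem of [BHLS23].

Here is a guide to the text. Chapter 2 proves that solvable covers are insensitive to $MU$-equivalences in a class of $T(n)$-local categories. For the sphere itself this is the announced result in Example 1.1(c), for which we claim no credit. We need it in other categories, and give a proof. Chapter 3 constructs the universal almost category, and shows that it belongs to that class once a Frobenius structure is imposed. Chapter 4 proves almost purity over $E_n^{nr}$ and descends the resulting covers to the sphere. Chapter 5 proves Theorem 1.3, by mapping an ultraproduct of cyclotomic layers through algebraic $K$-theory to a ring where idempotents can be computed.

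## 2. Finite covers and complex cobordism

### 2.1. Finite covers

Fix $p$ and $n\ge2$, and let $q=p^n$, $E=E_n^{nr}$ and $\mathbb G=\mathbb G_n^{nr}$. Let $\mathcal C$ be the $\infty$-category of $T(n)$-local spectra, with localization functor $L$. Unless we say otherwise, all constructions are implicitly localized, and $S$ is the unit of $\mathcal C$. We write $V$ for a generalized Moore spectrum of type $n$, and $\operatorname{Hom}$ for mapping spectra.

Homotopy fixed points for finite groups preserve colimits in $\mathcal C$ [Ku04]. An object of $\mathcal C$ is annihilated by $MU$ if and only if it is $K(n)$-acyclic.

A *tensor category* will mean a presentably symmetric monoidal $\infty$-category under $\mathcal C$. For a commutative algebra $A$ in a tensor category, let $\operatorname{Cov}(A)$ be the category of weak finite covers of $A$ in the sense of [Ma16, §6], which we simply call *covers*. Its opposite is a Galois category, possibly disconnected, whose $G$-torsors are the faithful $G$-Galois extensions of $A$. Covers are preserved by symmetric monoidal left adjoints, and a cover of a cover is a cover.

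Let $\operatorname{Idem}(A)$ be the Boolean algebra of idempotents in $\pi_0\operatorname{Hom}(1,A)$. This functor preserves limits; compare [Rog08, §10.2]. Maps of covers $B\to B'$ correspond to the idempotents of $B\wedge_AB'$ whose summand has degree one over $B'$.

### 2.2. Descendable approximations

In this section we work with $p$-local spectra, without $T(n)$-localization. The following lemma is well known.

**Lemma 2.2.1 (Smith).** *For each $\mu$ there are a nonzero finite spectrum $Z$ with even cells and a constant $c$ such that*
$$\operatorname{Ext}^{s,t}_{BP_*BP}(BP_*,BP_*(Z\wedge DZ))=0\quad\text{for }t<\mu s-c.$$

*Proof.* Let $\mathcal P$ be the algebra of reduced powers. Apply Smith's construction [Ra92, §6.4 and App. C] to a large complex projective space. It gives a summand $Z$ of a smash power such that any prescribed finite set of the operations $P^s_t\in\mathcal P$ with $s<t$ acts freely on $H^*Z$. By [MW81], $\operatorname{Ext}_{\mathcal P}(H^*Z,\mathbb F_p)$ then has a vanishing line of any prescribed positive slope. The same follows for $Z\wedge DZ$, and the algebraic Novikov spectral sequence [Ra86, §4.4] transfers the line to $BP$. □

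**Proposition 2.2.2.** *For each $r\ge1$ there is a sequence $X_1\to X_2\to\cdots$ of $\mathbb E_r$-rings such that*

*(a) the sphere lies in the thick tensor ideal generated by each $X_d$, and*

*(b) $X_\infty=\operatorname{colim}_dX_d$ lies in the thick tensor ideal generated by $MU$.*

*Proof.* Put $j=r+3$. Let $MU^{(2d)}$ be the $2d$-skeleton of $MU$, and let
$$v\colon K_d=(\Sigma^{-1}MU^{(2d)}/S)^{\wedge j}\to S$$
be the $j$-th smash power of the boundary map. The free $\mathbb E_{r+1}$-ring $A=\bigvee_{w\ge0}A_w$ on $K_d$ has two augmentations, given by $0$ and by $v$. Let $X_d=S\wedge_AS$, using $0$ on the left and $v$ on the right.

The map $v$ becomes null in $X_d$, also for $d=\infty$. So $X_\infty$ is a retract of its smash product with the cofiber of $K_\infty\to S$. That cofiber is built from finitely many $MU$-modules, which proves (b).

For (a), consider the cofiber sequence
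$$C=A_{\ge w_0}\wedge_AS\longrightarrow S\longrightarrow(A/A_{\ge w_0})\wedge_AS,$$
where $A$ acts on $S$ through $v$. The third term has a finite filtration with quotients $A_w\wedge X_d$. Choose $Z$ as in Lemma 2.2.1 with $\mu=2dj+1$. We will show that $C\to S\to Z\wedge DZ$ is null for large $w_0$. Then $Z$ is a retract of its smash product with the third term. As $Z$ has type $0$, (a) follows from the thick subcategory theorem [HS98].

Carry out the construction of $C\to S$ in $MU$-synthetic spectra [Ps23], starting from $(\Sigma^{-1}\nu(MU^{(2d)}/S))^{\wedge j}$. Inverting $\tau$ recovers the original map. The unordered configuration space of $w$ points in $\mathbb R^{r+1}$ is equivalent to a finite complex of dimension at most $(r+1)w$. By the skeleton filtration of the bar construction, $C$ is therefore built by attaching copies of $\Sigma^aK_d^{\wedge w}$ with $w\ge w_0$ and $a\le(r+2)w$. So the synthetic $C$ is built by attaching cells
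$$\Sigma^{-s}\nu S^t,\qquad s\ge w_0,\quad t\le2djs.$$
The object $\nu(Z\wedge DZ)$ is $\tau$-complete. Hence every map to it from such a cell is null, provided that the groups $\operatorname{Ext}^{s+i,t+i}$ and $\operatorname{Ext}^{s-1+i,t+i}$ of Lemma 2.2.1 vanish for all $i\ge0$ [BHS23, §9 and App. A]. They do when $w_0>\mu+c$. We can then construct a null-homotopy cell by cell. □

### 2.3. An invariance theorem

**Definition 2.3.1.** Let $\mathcal D'$ be a compactly generated tensor category, and let $\mathfrak m\to1$ be a map with $\mathfrak m\wedge(1/\mathfrak m)\simeq0$. Then $\mathcal D=\mathfrak m\wedge\mathcal D'$ is a tensor category with unit $\mathfrak m$. We call $\mathcal D$ *admissible* if $V\wedge\mathfrak m$ is compact.

For example, $\mathcal C$ is admissible.

If $\mathcal D$ is admissible, the category of compact left $A$-modules commutes with filtered colimits in the algebra $A\in\mathcal D$. To see this, lift the system of algebras to $\mathcal D'$ by the lax monoidal right adjoint. The claim is standard in $\mathcal D'$. The compact modules in $\mathcal D$ are the compact modules $M$ in $\mathcal D'$ for which $M\to M\wedge1/\mathfrak m$ is null, and this condition is attained at a finite stage.

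**Theorem 2.3.2.** *Let $\{A_\alpha\}$ be a filtered system of commutative algebras in an admissible category. Let $\operatorname{colim}_\alpha A_\alpha\to A$ be a map of commutative algebras whose fiber is annihilated by $MU$. Then $\operatorname{colim}_\alpha\operatorname{Idem}(A_\alpha)\cong\operatorname{Idem}(A)$. The functor*
$$\operatorname{colim}_\alpha\operatorname{Cov}(A_\alpha)\to\operatorname{Cov}(A)$$
*is fully faithful, and its image contains every faithful Galois extension with finite solvable group.*

*Proof.* For a prime $l$, let $\Phi(A)$ be the groupoid of faithful $C_l$-Galois extensions of $A$. We claim that $\Phi$ preserves filtered colimits and inverts maps whose fiber is annihilated by $MU$.

The claim implies the theorem. Automorphisms of the trivial extension are locally constant functions on the space of components, so we get the assertion about idempotents. Applied to smash products of covers, this gives full faithfulness. A solvable extension is an iterated cyclic extension of prime degree, so it lifts one step at a time. Its group action lifts by full faithfulness.

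We prove the claim in three steps. By finite Galois descent we may assume that all algebras contain a primitive $l$-th root of unity, of height $n$ if $l=p$.

*Step 1: $\Phi$ is corepresented by a finite spectrum.* Kummer theory identifies $\Phi(A)$ with
$$\operatorname{Map}(H\mathbb F_l,\operatorname{pic}A)\ \text{ for }l\ne p,\qquad\operatorname{Map}(\Sigma^nH\mathbb F_p,\operatorname{pic}A)\ \text{ for }l=p.$$
See [CSY24, Thm. 3.18] and [BCSY24, §4.3 and Cor. 7.35]. For $l\neq p$ we may replace $H\mathbb F_l$ by $W=S/l$, since $\tau_{\ge2}\operatorname{pic}A$ is $p$-local.

For $l=p$, choose a generalized Moore spectrum $V'$ of type $n+1$ that is an $\mathbb E_1$-ring [Bu22]. For large $i$, $\Sigma^{i-1}V'$ is the suspension spectrum of a connected space. Then
$$\operatorname{Map}(\Sigma^iV',\operatorname{pic}A)\simeq\operatorname{Map}(\Sigma^{i-1}V',\operatorname{Hom}(1,A))\simeq*.$$
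So we may replace $\Sigma^nH\mathbb F_p$ by a large skeleton $W$ of a finite type cell structure on it as a $V'$-module.

In both cases $\Phi(A)\simeq\operatorname{Map}(W,\operatorname{pic}A)$ with $W$ finite, connective and $T(n)$-acyclic.

*Step 2: $\Phi$ extends to algebras that are not commutative.* Choose $m\ge2$ and a finite $(m-1)$-connected complex $Y$ with $\Sigma^\infty Y\simeq\Sigma^mW$. For an $\mathbb E_{m+2}$-algebra $R$, put
$$\Phi(R)=\operatorname{Map}_*(Y,B^m\operatorname{Pic}R)=\operatorname{Map}_{\mathbb E_m}(\Omega^mY,\operatorname{Pic}R).$$
This agrees with the previous definition when $R$ is commutative. It preserves limits and filtered colimits in the variable $\operatorname{Pic}R$. It is a loop space, and for $i>m$
$$\pi_i\Phi(R)=[\Sigma^\infty\Sigma^{i-m-1}Y,\operatorname{Hom}(1,R)]=0.$$
Thus $\Phi$ takes $m$-truncated values.

If $R$ is an algebra under a ring $V$ of type $n$, its unit module is a retract of $R\wedge V$, hence compact. Then all invertible modules are compact. By the remark before the theorem, $\Phi$ preserves filtered colimits of such algebras.

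*Step 3: descent.* Let $r=m+3$, choose $V$ to be an $\mathbb E_r$-ring [Bu22], and put $D_d=V\wedge X_d$. For finite $d$, $V$ lies in the thick tensor ideal generated by $D_d$. So $D_d\wedge-$ is conservative.

If a cosimplicial $A$-module $M^\bullet$ splits after smashing with $D_d$, the Tot-tower of $V\wedge M^\bullet$ is pro-constant. As $V\wedge-$ is conservative and preserves limits, $D_d\wedge-$ preserves the totalization of $M^\bullet$. By the Barr–Beck descent criterion [Lu17, 4.7.5.3], the category of $A$-modules is the totalization of the categories of modules over the Amitsur complex $A\wedge D_d^{\wedge\bullet+1}$. Hence
$$\Phi(A)\simeq\operatorname{Tot}\Phi(A\wedge D_d^{\wedge\bullet+1}).$$
Totalizations of $m$-truncated spaces commute with filtered colimits. So this formula also holds for $d=\infty$, and its right hand side preserves filtered colimits in $A$. For $d=\infty$ it inverts the required maps, by Proposition 2.2.2(b). □

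The group $\mathbb G$ is pro-solvable. Applying the theorem to $S\to L_{K(n)}S$ gives compatible faithful $\mathbb G/U$-Galois extensions $S\to R_U$ in $\mathcal C$, for $U\subset\mathbb G$ open and normal, lifting the extensions $E^{hU}$ of [DH04], [Rog08, §5.4]. There is a $\mathbb G$-equivariant $K(n)$-equivalence
$$\operatorname{colim}_UR_U\longrightarrow E.\tag{2.3.3}$$

## 3. Towers and almost modules

### 3.1. The universal almost category

Let $\mathbb T$ be the circle group and $\lambda$ its standard character. Form the colimit of tensor categories
$$\mathcal E=\operatorname{colim}\bigl(\mathcal C^{B\mathbb T}\to\mathcal C^{B\mathbb T}\to\cdots\bigr)$$
along restriction by the $p$-th power map. It is also the limit along the right adjoints $(-)^{hC_p}$. These preserve colimits, so $\mathcal E$ is compactly generated.

Write $X_{(k)}$ for the image of an object $X$ in the $k$-th term. The $p$-th power map induces a symmetric monoidal automorphism $\varphi$ of $\mathcal E$, with $\varphi X_{(k+1)}=X_{(k)}$. We use this formula to define $X_{(k)}$ for all $k\in\mathbb Z$.

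Let $S^{\lambda_k}=(S^\lambda)_{(k)}$. Raising to the $p$-th power gives maps $S^{\lambda_{k+1}}\to S^{\lambda_k}$ under $S$. Put
$$\mathfrak m=\operatorname*{colim}_{k\to\infty}S^{-\lambda_k},\qquad\text{so that}\qquad S/\mathfrak m=\operatorname*{colim}_{k\to\infty}D(\mathbb T_+)_{(k)}.$$

**Lemma 3.1.1.** $\mathfrak m\wedge S/\mathfrak m\simeq0$.

*Proof.* This object is the colimit of the $(S^{-\lambda}\wedge D\mathbb T_+)_{(k)}$. View the $k$-th transition map in the $(k+1)$-st copy of $\mathcal C^{B\mathbb T}$. Its target is coinduced from the trivial group. The adjoint map of spectra has the degree $p$ map of $S^{-2}$ as a smash factor. So every transition map is divisible by $p$, and the colimit vanishes after smashing with $V$. □

We call $\mathcal E^a=\mathfrak m\wedge\mathcal E$ the *universal almost category*. It is preserved by $\varphi$.

### 3.2. Towers

Regard $C_{p^k}$ as a subgroup of $\mathbb T$, and identify $C_{p^{k+1}}/C_p$ with $C_{p^k}$ by the $p$-th power map.

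**Definition 3.2.1.** A *tower* $B$ is a sequence of commutative algebras $B_k\in\mathcal C$ with $C_{p^k}$-action, for $k\ge0$, together with equivariant equivalences $B_k\simeq B_{k+1}^{hC_p}$. Its *shift* $B[j]$ has $B[j]_k=B_{j+k}$, with the restricted action.

Products and filtered colimits of towers are formed termwise. In any tower $B_0\to B_k$ is Galois [BCSY24, Thm. B], and it is faithful by Tate vanishing [Rog08, 6.3.3]. Galois descent therefore gives a symmetric monoidal left adjoint
$$y_B\colon\mathcal E\to\operatorname{Mod}_{B_0},\qquad y_B(X_{(k)})=(X\wedge B_k)^{hC_{p^k}}.$$
It is compatible with base change along maps of towers, and the formula shows that
$$B_j\wedge_{B_0}y_B\simeq y_{B[j]}\circ\varphi^j.\tag{3.2.2}$$

For $A\in\mathcal E^a$, define the *almost sections*
$$\Gamma(A;B)=\operatorname{Hom}_{B_0}(y_B\mathfrak m,y_BA).$$
If $A$ is a commutative algebra, this is a commutative ring spectrum, natural in $A$ and $B$.

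**Lemma 3.2.3.** *If $A$ is dualizable in $\mathcal E^a$, then $\Gamma(A;-)$ preserves products.*

*Proof.* We have $\Gamma(A;B)=\operatorname{Hom}_{B_0}(y_BM,B_0)$ with $M$ the dual of $A$. For $M=X_{(k)}$ this expression is $\operatorname{Hom}(X,B_k)^{hC_{p^k}}$, which preserves products. Such objects generate $\mathcal E$ under colimits. □

**Example 3.2.4.** Let $S[\omega_{p^\infty}]$ be the $\mathbb Z_p^\times$-extension of [CSY24], and let $S_\infty$ be its fixed ring under the torsion subgroup. With the generator $1+2p$, the finite layers of $S_\infty$ form the *cyclotomic tower* $S_\bullet$. Since $\mathbb T/C_{p^k}\simeq B\mathbb Z$,
$$y_{S_\bullet}(S/\mathfrak m)=\operatorname{colim}_kS_k^{h\mathbb Z}=S_\infty^{h\mathbb Z}.$$
Hence $J=T(n)\wedge y_{S_\bullet}\mathfrak m$. So $\Gamma(-;S_\bullet)=L_Jy_{S_\bullet}$ is a symmetric monoidal left adjoint from $\mathcal E^a$ to the $J$-local category, and $\Gamma(\mathfrak m;S_\bullet)=L_JS$.

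### 3.3. Frobenius structures

For $m\ge1$, let $\mathcal E^{h\varphi^m}$ be the tensor category of objects $M\in\mathcal E$ with an equivalence $\varphi^mM\simeq M$. It is compactly generated, because the forgetful functor is conservative and preserves limits and colimits. Put $\mathcal D_m=\mathfrak m\wedge\mathcal E^{h\varphi^m}$.

For $M\in\mathcal E$ let $M(k)=\operatorname{Hom}(S^{-\lambda_k},M)$. There are restriction maps $\rho\colon M(k+1)\to M(k)$, with limit $\operatorname{Hom}(\mathfrak m,M)$. Let
$$\Theta M=\operatorname*{colim}_{k\to-\infty}M(k).$$

**Proposition 3.3.1.** *(a) For $M\in\mathcal E^{h\varphi^m}$, the map $\operatorname{Hom}(\mathfrak m,M)\to\Theta M$ is an equivalence on $\varphi^m$-homotopy fixed points.*

*(b) The category $\mathcal D_m$ is admissible.*

*Proof.* (a) The equivalences $\varphi^m\colon M(k+m)\simeq M(k)$ identify the sequence $\{M(mi)\}_{i\in\mathbb Z}$ with the iteration of a single self-map $\psi$ of $M(0)$. On its limit and on its colimit, $\varphi^m$ is inverse to $\psi$. The map $\psi$ induces an equivalence of $\operatorname{fib}(1-\psi)$. So this fiber is the same for the limit, for $M(0)$ and for the colimit.

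(b) By the proof of (a), we must show that
$$\operatorname{fib}\bigl(\rho^m-\varphi^m\colon M(m)\to M(0)\bigr)$$
preserves colimits in $M$, as a functor to $\mathcal C$. Let $M'=\operatorname{Hom}(S^{\lambda_m},M)$, with the self-map
$$\theta\colon M'\xrightarrow{\varphi^m}\operatorname{Hom}(S^{\lambda_0},M)\to M'.$$
The limit along $\theta$ is $\operatorname{Hom}(\operatorname{colim}_{k\to-\infty}S^{\lambda_k},M)$. This vanishes, since the colimit can be formed in the $0$-th term, where the underlying maps have degree $p$. So $1-\theta$ is an equivalence.

The maps $S^{-\lambda_k}\to S\to S^{\lambda_m}$ give a map from $1-\theta$ to $\rho^m-\varphi^m$. We may therefore replace $M(k)$ by $M(k)/M'$, for $k=0,m$. These quotients are corepresented by objects of the $m$-th term that are finitely built from orbits $\mathbb T/C_{p^i+}$ smashed with invertible objects. They preserve colimits because $(-)^{hC_{p^i}}$ does. □

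## 4. Almost purity

### 4.1. The generic fiber

Let $I_n\subset\pi_0E$ be the maximal ideal. Write $E^0(B\mathbb T)=\pi_0E[[x]]$, with $[p](x)\equiv x^q$ modulo $I_n$. Homotopy fixed points identify $E$-modules with $\mathbb T$-action with $x$-complete $E^{B\mathbb T}$-modules [MNN17, §7]. Passing to the colimit, the category $\mathcal E_E$ of $E$-modules in $\mathcal E$ is that of $x$-complete modules over the completed colimit $P^+$ of the rings $E^{B\mathbb T}$.

Let $x_k$ be the coordinate in the $k$-th term, and $x=x_0$. The functor $\varphi$ is base change along the $E$-algebra automorphism with $\varphi(x_k)=x_{k-1}=[p](x_k)$. The map $S^{-\lambda_k}\to S$ becomes multiplication by $x_k$. In particular every $x_k$ acts as zero on $S/\mathfrak m$-modules.

The rings $P^+$ and $P=P^+[1/x]$ are even periodic, the standard generators of $I_n$ form a regular sequence on them, and
$$\pi_0P^+/I_n=\bar{\mathbb F}_p[[x^{1/p^\infty}]],\qquad\pi_0P/I_n=\bar{\mathbb F}_p((x^{1/p^\infty})).$$
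For $M\in\mathcal E_E$ we have $\Theta M=M[1/x]$. This functor is lax symmetric monoidal, commutes with $\varphi$, and inverts $\mathfrak m\wedge M\to M$.

**Definition 4.1.1.** An object $M\in\mathcal E_E$ is *bounded* if $V\wedge M$ lies in the thick subcategory generated by $V\wedge P^+$ and by the modules on which some power of $x$ is null.

Thus $M$ is bounded if and only if $\mathfrak m\wedge M$ is, and bounded objects are closed under smash products.

**Theorem 4.1.2.** *The functor $\Theta$ is a fully faithful symmetric monoidal functor from the bounded $E$-modules in $\mathcal D_m$ to $(\operatorname{Mod}_P)^{h\varphi^m}$. Its image contains every object that is finite free over $P$.*

*Proof.* For $M$ bounded and $M'\in\mathcal E_E$ arbitrary, the maps
$$\Theta M\wedge_P\Theta M'\to\Theta(M\wedge M'),\qquad\Theta\operatorname{Hom}_{P^+}(M,M')\to\operatorname{Hom}_P(\Theta M,\Theta M')\tag{4.1.3}$$
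are equivalences. This can be checked on the generators in Definition 4.1.1, where it is clear. The first map gives monoidality. Taking fixed points in the second and using Proposition 3.3.1(a) gives full faithfulness.

Let $M$ be free of rank $d$ over $P$, with a $\varphi^m$-structure. We first lift $M\wedge DV$. Let $\Lambda=(P^+)^d\wedge DV$ and identify $\Lambda[1/x]$ with $M\wedge DV$. The structure map is then an element of $\pi_0\operatorname{Hom}_{P^+}(\varphi^m\Lambda,\Lambda)[1/x]$.

Rescaling the identification by $x^c$ multiplies this element by $(\varphi^m(x)/x)^c$. Now $\varphi^m(x)/x\equiv x^{q^m-1}$ modulo $I_n$, and $I_n$ acts nilpotently on $\Lambda$. So for large $c$ the structure map comes from a map $f\colon\varphi^m\Lambda\to\Lambda$. The cofiber of $f$ is perfect and vanishes when $x$ is inverted, so it is killed by some $x^a$.

Using the translates of $f$, form
$$\Lambda_\infty=\operatorname{colim}\bigl(\Lambda\to\varphi^{-m}\Lambda\to\varphi^{-2m}\Lambda\to\cdots\bigr).$$
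This object has a $\varphi^m$-structure. The cofiber of $\Lambda\to\varphi^{-jm}\Lambda$ is killed by $z_j=(x_mx_{2m}\cdots x_{jm})^a$. It is also killed by $I_n^b$, with $b$ independent of $j$, since $\varphi^{-jm}\Lambda\simeq\Lambda$.

As $\sum_{j\ge1}q^{-jm}\le1$, we have $x^a\in(z_j)+I_n$. So $x^{ab}$ kills all these cofibers, and $x^{2ab}$ kills their colimit. Hence $\Lambda_\infty$ is bounded, and $\Theta(\mathfrak m\wedge\Lambda_\infty)\simeq M\wedge DV$ compatibly with $\varphi^m$.

Finally, choose a tower of generalized Moore spectra $V_i$ with $S\simeq\operatorname{colim}_iDV_i$ in $\mathcal C$. By full faithfulness the sequence $\{M\wedge DV_i\}$ lifts to a sequence of bounded objects. After smashing with $V$ the original sequence is ind-constant, and therefore so is the lifted one. The colimit of the lifted sequence is thus bounded, and it lifts $M$. □

Write $\operatorname{Et}(F)$ for the category of finite étale $F$-algebras, and order the integers $m$ by divisibility.

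**Corollary 4.1.4.** *There is a fully faithful functor*
$$\operatorname{Et}(F)\longrightarrow\operatorname{colim}_m\operatorname{Cov}(\mathfrak m\wedge E\in\mathcal D_m),\qquad F'\mapsto A_{F'},$$
*preserving finite products and tensor products, whose image is stable under $\mathbb G$. Each $A_{F'}$ is bounded, and $\Theta A_{F'}$ is the étale $P$-algebra determined by $F'$.*

*Proof.* Finite étale algebras are unchanged by perfection and completion of $F$. They lift uniquely to $\pi_0P$, and then to $P$ [Lu17, 7.5.0.6]. They are finite free, since $\pi_0P$ is local.

By Krasner's lemma each $F'$ is defined over some $\mathbb F_{q^m}((x))$. The $q^m$-th power map of that model gives a $\varphi^m$-structure. Since morphism sets in $\operatorname{Et}(F)$ are finite, any morphism respects any chosen structures once $m$ is sufficiently divisible. So $\operatorname{Et}(F)$ is the colimit over $m$ of the categories of finite étale $P$-algebras with $\varphi^m$-structure. Now apply Theorem 4.1.2. This description of the image is invariant under $\mathbb G$.

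It remains to see that we get covers, and for this we may assume that $F'$ is $G$-Galois. Then $A=A_{F'}$ is dualizable and $A\wedge_EA\simeq\prod_GA$. The fiber $I\to P$ of the unit of $\Theta A$ is null on underlying modules, so its smash square is null compatibly with $\varphi^m$. By full faithfulness the same holds for $A$. Hence $A$ is faithful, and it is Galois by [Rog08, 6.3.2]. □

### 4.2. Descent to the sphere

Let $\mathcal G\subset\operatorname{colim}_m\operatorname{Cov}(\mathfrak m\in\mathcal D_m)$ be the full subcategory of those $A$ for which $E\wedge A$ lies in the image of $\operatorname{Et}(F)$. Write $F_A$ for the corresponding $F$-algebra. It carries a semilinear action of $\mathbb G$.

**Proposition 4.2.1.** *The opposite of $\mathcal G$ is a connected Galois category with group $\Pi_n$.*

*Proof.* The subcategory $\mathcal G$ is closed under finite products, smash products, summands and subcovers, so its opposite is a Galois category. It contains the $\mathbb G/U$-Galois objects $\mathfrak m\wedge R_U$.

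By Proposition 3.3.1(b), Theorem 2.3.2 applies in each $\mathcal D_m$ to the map (2.3.3). The transition maps of the system $\mathfrak m\wedge R_U$ are faithful, so its idempotents inject into $\operatorname{Idem}(\mathfrak m\wedge E)=\{0,1\}$. Thus each $\mathfrak m\wedge R_U$ is connected.

The same theorem shows that base change to $E$ is a fully faithful functor
$$\operatorname{colim}_U\mathcal G_{\mathfrak m\wedge R_U/}\longrightarrow\operatorname{Et}(F).$$
The group $G_F$ is pro-solvable. So for $F'$ Galois, $A_{F'}$ descends to a cover $A$ of some $\mathfrak m\wedge R_U$. Then $E\wedge A$ is a finite product of $\mathbb G$-translates of $A_{F'}$, so $A\in\mathcal G$. The functor is therefore an equivalence. This says that the group of $\mathcal G$ is an extension of $\mathbb G$ by $G_F$.

The group $\Pi_n$ acts on the fiber functor $A\mapsto\operatorname{Hom}_F(F_A,F^{sep})$. This gives a homomorphism from $\Pi_n$ to the group of $\mathcal G$ that is the identity on $G_F$ and on $\mathbb G$. It is therefore bijective. □

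This defines the topology on $\Pi_n$. Let $A_N\in\mathcal G$ be the connected Galois object belonging to an open normal subgroup $N$, and put
$$B_N=\Gamma(A_N;S_\bullet).$$
By Example 3.2.4 these are compatible faithful $J$-local Galois extensions of $L_JS$. This proves Theorem 1.2(b).

### 4.3. The absolute Galois group of $\mathbb Q_p$

*Proof of Theorem 1.2(a).* The Lubin–Tate formal $W(\mathbb F_q)$-module with $[p](x)=px+x^q$ has its group law defined over $\mathbb Z_p$. We may take its reduction as the Honda formal group. Choose a compatible sequence $(\pi_j)$ of primitive $p^j$-torsion points. It defines an element $x$ of the tilt $\mathbb C_p^\flat$, and so an embedding of $F$. The separable closure of $F$ is dense in $\mathbb C_p^\flat$ [Wi83], [Sc12].

An element $\sigma\in G_{\mathbb Q_p}$ sends $(\pi_j)$ to $([a]\pi_j)$ for some $a\in W(\mathbb F_q)^\times$. So it sends $x$ to $[a](x)$, and acts on $\bar{\mathbb F}_p$ in the usual way. It therefore acts on $F$ through $\mathbb G$. We obtain a homomorphism $G_{\mathbb Q_p}\to\Pi_n$, which is injective because the action on $\mathbb C_p^\flat$ is faithful. It is continuous by [NiS07], since $G_{\mathbb Q_p}$ is topologically finitely generated. □

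## 5. Detection at height two

From now on $n=2$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$ that contains $m\mathbb N$ for every $m\ge1$. We write $\prod_{\mathcal U}$ for the ultraproduct, the colimit of the products indexed by the members of $\mathcal U$.

### 5.1. Asymptotic constancy

Let $\ell$ be the $p$-complete connective Adams summand, which is $ku$ for $p=2$. Let $\mathbb Z$ act on it through $\psi^{1+2p}$. Put $Y_k=\mathbb R/p^k\mathbb Z$ and
$$Q_k=LK(\ell^{hp^k\mathbb Z}),\qquad Q'_k=LK(\ell^{Y_k}).$$
We use the following results.

(K1) The functor $LK$ inverts $(T(1)\vee T(2))$-equivalences of ring spectra [LMMT24], [CMNN24]. It satisfies descent for $T(1)$-local Galois extensions with group a finite $p$-group [CMNN24, Cor. 4.16]. So $Q$ and $Q'$ are towers.

(K2) For $T(1)$-local $R$ there are natural, multiplicative and equivariant equivalences $LK(R[\omega_{p^i}])\simeq LK(R)[\omega_{p^i}]$, for $i\le\infty$ [BMCSY25, Thm. B]. Here the roots of unity have height one on the left and height two on the right.

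(K3) The trace $LK(R^{h\mathbb Z})\to L\,TC(R^{h\mathbb Z})$ is an equivalence for connective $R$ with $\mathbb Z$-action [Le22], [BHLS23, §§1.2 and 6].

(K4) Let $V'$ be finite of type $3$. For $k\gg0$, $V'\wedge TC(\ell^{hp^k\mathbb Z})$ is bounded and is equivalent to $V'\wedge TC(\ell^{B\mathbb Z})$. This is [BHLS23, Thm. C], which applies to $\ell$ by [HW22].

The $K(1)$-localization of $\ell$ is the fixed ring of $\mu_{p-1}$ in the height one $p^\infty$-cyclotomic extension. So (K1) and (K2) give a map of towers $S_\bullet\to Q$, and an equivalence
$$Q'_k\simeq LK\bigl((L_{K(1)}S^0)^{Y_k}\bigr)\wedge S[\omega_{p^\infty}]^{h\mu_{p-1}}.\tag{5.1.1}$$
Under (5.1.1), the Adams operations on $\ell$ correspond to the Galois action on the second factor.

We need a multiplicative form of (K4). It holds in the ultraproduct.

**Proposition 5.1.2.** *There is an equivalence of towers $\prod_{\mathcal U}Q[k]\simeq\prod_{\mathcal U}Q'$ that commutes with the Adams operations.*

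*Proof.* Until the last paragraph we work with $p$-complete spectra. Let $\ell_k=\ell^{hp^k\mathbb Z}$, viewed as an algebra over $\mathbb B=S^{B\mathbb Z}$ through $p^k\mathbb Z\cong\mathbb Z$.

The diagonal $\ell\to\prod_{\mathcal U}\ell$ is an equivalence. The ultraproduct of the operations $(\psi^{1+2p})^{p^k}$ is a ring automorphism that induces the identity on homotopy. The automorphism space of $\ell$ is the discrete group of Adams operations [Rog08, 11.1.2], so this automorphism is canonically the identity. Hence $\ell_\infty=\prod_{\mathcal U}\ell_k$ is canonically $\ell^{B\mathbb Z}$.

Let $M_k$ be uniformly bounded below $\mathbb B$-modules. We claim that $\ell_k\wedge_{\mathbb B}-$ preserves connectivity, and that
$$\ell_\infty\wedge_{\mathbb B}\prod_{\mathcal U}M_k\simeq\prod_{\mathcal U}(\ell_k\wedge_{\mathbb B}M_k).\tag{5.1.3}$$
Suppose $C$ is $d$-connective, with a $\mathbb Z$-action that is locally unipotent on homotopy. Then $C$ can be built from spheres of dimension at least $d$ with trivial action, since a nonzero locally unipotent module has nonzero invariants. So $C^{h\mathbb Z}\wedge_{\mathbb B}-$ raises connectivity by $d$. The case $C=\ell/p$ gives the first claim.

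For the second, choose a map from a finite torsion spectrum $W$ to $\ell/p$ with $d$-connective cofiber. The group $[W,\ell/p]$ is finite, so for large $k$ the map can be made $p^k\mathbb Z$-equivariant, with trivial action on $W$. Then both sides of (5.1.3) agree modulo $p$ with $W\wedge\prod_{\mathcal U}M_k$, in a range that grows with $d$.

The ring $\mathcal T=THH(\mathbb B)$ is bounded below [BHLS23, §3]. For a commutative $\mathbb B$-algebra $R$ and a $\mathcal T$-module $M$, the cyclic bar construction presents $THH(R)\wedge_{\mathcal T}M$ as a geometric realization. Its $i$-th term is obtained from $M$ by applying $R\wedge_{\mathbb B}-$ a total of $i+1$ times. In our case all terms are uniformly bounded below, so realization commutes with the ultraproduct. By (5.1.3), the natural map
$$THH(\ell_\infty)\wedge_{\mathcal T}\prod_{\mathcal U}\mathcal T\longrightarrow\prod_{\mathcal U}THH(\ell_k)$$
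is an equivalence of commutative cyclotomic rings. The same argument applies to the constant family $\ell^{B\mathbb Z}$, with the same left hand side.

On uniformly bounded below cyclotomic spectra, $p$-complete $TC$ preserves products and filtered colimits [CMM21, Thm. 2.7]. Therefore
$$\prod_{\mathcal U}TC(\ell_k)\simeq\prod_{\mathcal U}TC(\ell^{B\mathbb Z}).$$
No choices enter into this equivalence. So it is natural for the covers $Y_j\to Y_0$, for their deck transformations, and for the Adams operations.

Let $v$ be a $v_2$-self map of $V$. By (K4), $v$ acts bijectively on $\pi_*(V\wedge TC(\ell_k))$ above a degree independent of $k\gg0$, and likewise for $\ell^{B\mathbb Z}$. Hence $L$ carries both ultraproducts to the corresponding ultraproducts in $\mathcal C$. Now apply (K3). □

### 5.2. A tower of Tate spectra

Let $e=\tau_{\ge0}E$, with $\pi_*e=\pi_0E[u]$. Let $H=e^{tC_p}$ be the unlocalized Tate construction, with its residual action of $\mathbb T/C_p\cong\mathbb T$. By [NS18, II.4.1–2],
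$$H^{h\mathbb T}=e^{t\mathbb T},\qquad H^{hC_{p^j}}=e^{tC_{p^{j+1}}}=e^{t\mathbb T}/[p^{j+1}](t).$$
Here $\pi_*e^{t\mathbb T}=\pi_0E[[s]][t^{\pm1}]$, with $s=ut$. The class $u$ is nilpotent modulo $I_2$ in each $H^{hC_{p^j}}$, so these rings are $T(2)$-acyclic. Their ultraproduct is not. Put
$$\Omega'_k=L\prod_{\mathcal U}H^{hC_{p^{i-k}}},\qquad\Omega_k=\prod_{\mathcal U}\Omega'_k.$$
The first ultraproduct is formed in spectra, over $i\ge k$. The second is an ultrapower in $\mathcal C$. Both are $E$-algebras with an action of $\mathbb T\cong\mathbb T/C_{p^{i-k}}$.

If $X$ is an $e$-module with $C_p$-action, then $X^{tC_p}$ is an $H$-module, and so
$$L(X^{hC_p})\simeq L(X_{hC_p})\simeq(LX)^{hC_p}.$$
Applying this to the products above and passing to the colimit gives $\Omega'_k\simeq(\Omega'_{k+1})^{hC_p}$. Thus $\Omega'$ and $\Omega$ are towers.

**Proposition 5.2.1.** *For $A\in\mathcal G$, the natural map $\operatorname{Idem}(F_A)\to\operatorname{Idem}\Gamma(A;\Omega)$ is bijective.*

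*Proof.* With its circle actions, the sequence $(\Omega_k)$ is a commutative algebra $\tilde\Omega$ in $\mathcal E_E$. As a $P^+$-algebra it is $\Omega_0^{h\mathbb T}$. By the projection formula, $y_\Omega M$ is the underlying spectrum of the $0$-th term of $M\wedge\tilde\Omega$. So $\Gamma(A;\Omega)$ has a circle action with homotopy fixed points $\operatorname{Hom}(\mathfrak m,A\wedge\tilde\Omega)$. As $\mathbb T$ is connected, these two rings have the same idempotents.

It therefore suffices to show that
$$B=\operatorname{Hom}(\mathfrak m,A_{F'}\wedge_E\tilde\Omega)$$
has exactly two idempotents when $F'$ is a field. We may assume that $F'/F$ is Galois, with group $G$.

We first compute $\tilde\Omega$. By the formulas for $H$, it is the $x$-completion of $\prod_{\mathcal U}L\prod_{\mathcal U}e^{t\mathbb T}$, where $x$ acts in the $i$-th inner factor by $[p^{i+1}](s)$. So it is even, and $\pi_0\tilde\Omega/I_2$ is the $x$-adic completion $\hat{\mathcal V}$ of
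$$\mathcal V=\prod_{\mathcal U}\Bigl(\prod_{\mathcal U}\bar{\mathbb F}_p[[s]]\Bigr)[1/s],\qquad x=(s^{q^{i+1}})_i.$$
This is a henselian valuation ring, in which $x$ is a nonzero non-unit.

For each $i$, the extension $F\to\bar{\mathbb F}_p((s))$ given by $x\mapsto s^{q^{i+1}}$ is purely inseparable. So $F'\otimes_F\bar{\mathbb F}_p((s))$ is a field. The ring $F'\otimes_F\mathcal V[1/x]$ embeds in an iterated ultraproduct of these fields, and is thus a domain. By Elkik's theorem [GR03, 5.4.53–54], $F'\otimes_F\hat{\mathcal V}[1/x]$ is connected. By (4.1.3) this ring is $\pi_0B[1/x]/I_2$. Hence $B[1/x]$ has exactly two idempotents.

It remains to show that an idempotent $\epsilon$ of $B$ that vanishes in $B[1/x]$ is zero. Replacing it by $1-\prod_{g\in G}(1-g\epsilon)$, we may assume that it lies in $B_1=B^{hG}=\operatorname{Hom}(\mathfrak m,\tilde\Omega)$.

The cofiber of $\tilde\Omega\to B_1$ is an $S/\mathfrak m$-module, and $\hat{\mathcal V}$ has no $x$-torsion. So the $x$-power torsion in $\pi_*(B_1/I_2)$ is killed by every $x_k$. This applies to all of $\pi_*(\epsilon B_1/I_2)$, and gives $\mathfrak m\wedge\epsilon B_1\simeq0$. Since $B_1$ is the endomorphism ring of the $\tilde\Omega$-module $\mathfrak m\wedge\tilde\Omega\simeq\mathfrak m\wedge B_1$, we conclude that $\epsilon=0$. □

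### 5.3. The trace map

**Proposition 5.3.1.** *There is a map of towers $Q'\to\Omega'$. For each $g\in\mathbb G$, it intertwines an Adams operation on $Q'$ with the action of $g$ on $\Omega'$.*

*Proof.* Let $\mathcal LY$ be the free loop space of $Y$, and give $H^{\mathcal LY}$ the diagonal circle action. By the universal property of $THH$, evaluation at the base point extends to an equivariant ring map $THH(H^Y)\to H^{\mathcal LY}$. With the multiplicative trace [BGT14] we obtain a ring map
$$K(H^Y)\longrightarrow(H^{\mathcal LY})^{h\mathbb T},$$
natural in $Y$.

For $i\ge k$, the positively oriented loops in $Y_k$ of constant speed and length $p^i$ form an orbit $\mathbb T/C_{p^{i-k}}$. The deck group of $Y_k\to Y_0$ acts on this orbit through $C_{p^i}/C_{p^{i-k}}$, and the orbits are compatible as $k$ varies. Restricting to them gives compatible equivariant maps
$$K(H^{Y_k})\longrightarrow\prod_{i\ge k}H^{hC_{p^{i-k}}},$$
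and hence maps $LK(H^{Y_k})\to\Omega'_k$.

As $H$ is $T(2)$-acyclic, (K1) gives $LK(H^{Y_k})\simeq LK((L_{K(1)}H)^{Y_k})$. The unit of $L_{K(1)}H$ now provides a $\mathbb G$-invariant map from the first factor of (5.1.1) to $\Omega'_k$. On the second factor we use $S[\omega_{p^\infty}]\to E\to\Omega'_k$, which is equivariant for the cyclotomic character of $\mathbb G$. □

### 5.4. Surjectivity

We have constructed maps of towers
$$\prod_{\mathcal U}S_\bullet[k]\longrightarrow\prod_{\mathcal U}Q[k]\simeq\prod_{\mathcal U}Q'\longrightarrow\Omega.$$
Let $A\in\mathcal G$ be represented in $\mathcal D_m$. For $k\in m\mathbb N$, its Frobenius structure and (3.2.2) give a ring map $\Gamma(A;S_\bullet)\to\Gamma(A;S_\bullet[k])$. Using Lemma 3.2.3 we obtain
$$\delta_A\colon\Gamma(A;S_\bullet)\longrightarrow\Gamma\Bigl(A;\prod_{k\in m\mathbb N}S_\bullet[k]\Bigr)\longrightarrow\Gamma(A;\Omega).$$
This ring map is independent of $m$, by the choice of $\mathcal U$, and it is natural in $A$. Write $\delta$ for $\delta_{\mathfrak m}\colon L_JS\to\Gamma(\mathfrak m;\Omega)$.

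**Lemma 5.4.1.** *For each $g\in\mathbb G$ we have $g\delta\simeq\delta$.*

*Proof.* The map $\delta$ factors through
$$\Gamma\Bigl(\mathfrak m;\prod_kQ[k]\Bigr)=\prod_kL_JQ_k.$$
By Propositions 5.1.2 and 5.3.1, the action of $g$ lifts to an Adams operation on this ring. The ring is $J$-local, so it receives a unique ring map from $L_JS$. □

*Proof of Theorem 1.3.* By Proposition 5.2.1, $\Gamma(\mathfrak m;\Omega)$ is connected. So $\delta$ determines a component $\mathfrak b$ of $L_JS$.

Let $N\subset\Pi_2$ be open and normal, let $G=\Pi_2/N$, and let $X$ be the set of components of $B_N$ above $\mathfrak b$. Since $\operatorname{Idem}(B_N)^G=\operatorname{Idem}(L_JS)$, the group $G$ acts transitively on $X$.

Let $U\subset\mathbb G$ be the image of $N$. The components of $F_{A_N}$ form the $G$-set $\mathbb G/U$. By Proposition 5.2.1, $\delta_{A_N}$ induces a $G$-map $\mathbb G/U\to X$. So $G_F$ acts trivially on $X$. Hence $X$ is unchanged if we replace $N$ by $NG_F$, and we may assume that $A_N=\mathfrak m\wedge R_U$.

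In this case $\delta_{A_N}$ is the map
$$\delta\wedge1\colon L_JS\wedge R_U\longrightarrow\Gamma(\mathfrak m;\Omega)\wedge R_U\simeq\prod_{\mathbb G/U}\Gamma(\mathfrak m;\Omega).$$
The splitting comes from $E\wedge R_U\simeq\prod_{\mathbb G/U}E$, so the automorphisms $g\wedge1$ permute the factors transitively. By Lemma 5.4.1 they fix every idempotent in the image of $\delta\wedge1$. These idempotents are therefore $0$ and $1$. So the surjection $\mathbb G/U\to X$ is constant, and $X$ is a point.

Thus the functor from $\mathcal G$ to $J$-local covers, localized at $\mathfrak b$, preserves connected objects. This means that $G_J\to\Pi_2$ is surjective. □

Corollary 1.4 follows from Theorems 1.2(a) and 1.3. For its last assertion, the maximal pro-$p$ quotient of $G_F$ is free of infinite rank, and its tame quotient is $\prod_{l\ne p}\mathbb Z_l$.

**Question 5.4.2.** At height two, is $L_JS$ connected, and is $G_J\to\Pi_2$ an isomorphism? Does Theorem 1.3 hold for $n\ge3$? Our restriction to height two comes from Chapter 5, which uses that $\ell$ is commutative, has the Lichtenbaum–Quillen property, and is a connective model of the height one cyclotomic extension.

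## References

[BCSY24] T. Barthel, S. Carmeli, T. M. Schlank and L. Yanovski, *The chromatic Fourier transform*, Forum Math. Pi **12** (2024).

[BGT14] A. J. Blumberg, D. Gepner and G. Tabuada, *Uniqueness of the multiplicative cyclotomic trace*, Adv. Math. **260** (2014).

[BHLS23] R. Burklund, J. Hahn, I. Levy and T. M. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.

[BHS23] R. Burklund, J. Hahn and A. Senger, *On the boundaries of highly connected, almost closed manifolds*, Acta Math. **231** (2023).

[BMCSY25] S. Ben-Moshe, S. Carmeli, T. M. Schlank and L. Yanovski, *Descent and cyclotomic redshift for chromatically localized algebraic K-theory*, J. Amer. Math. Soc. **38** (2025).

[BR08] A. Baker and B. Richter, *Galois extensions of Lubin–Tate spectra*, Homology Homotopy Appl. **10** (2008).

[Bu22] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.

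[CGT26] *Chromatic Galois theory*, arXiv:2612.36482.

[CMM21] D. Clausen, A. Mathew and M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. **34** (2021).

[CMNN24] D. Clausen, A. Mathew, N. Naumann and J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions on ring spectra*, Ann. Sci. Éc. Norm. Supér. **57** (2024).

[CSY24] S. Carmeli, T. M. Schlank and L. Yanovski, *Chromatic cyclotomic extensions*, Geom. Topol. **28** (2024).

[DH04] E. S. Devinatz and M. J. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology **43** (2004).

[GR03] O. Gabber and L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800, Springer, 2003.

[HS98] M. J. Hopkins and J. H. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. **148** (1998).

[HW22] J. Hahn and D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. **196** (2022).

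[Ke24] S. Keidar, *On the telescopic Picard group*, arXiv:2412.07716.

[Ku04] N. J. Kuhn, *Tate cohomology and periodic localization of polynomial functors*, Invent. Math. **157** (2004).

[Le22] I. Levy, *The algebraic K-theory of the K(1)-local sphere spectrum via TC*, arXiv:2209.05314.

[LMMT24] M. Land, A. Mathew, L. Meier and G. Tamme, *Purity in chromatically localized algebraic K-theory*, J. Amer. Math. Soc. **37** (2024).

[Lu17] J. Lurie, *Higher algebra*, 2017.

[Ma16] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. **291** (2016).

[MNN17] A. Mathew, N. Naumann and J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. **305** (2017).

[MW81] H. Miller and C. Wilkerson, *Vanishing lines for modules over the Steenrod algebra*, J. Pure Appl. Algebra **22** (1981).

[NiS07] N. Nikolov and D. Segal, *On finitely generated profinite groups I*, Ann. of Math. **165** (2007).

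[NS18] T. Nikolaus and P. Scholze, *On topological cyclic homology*, Acta Math. **221** (2018).

[Ps23] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. **232** (2023).

[Ra86] D. C. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, Academic Press, 1986.

[Ra92] D. C. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Studies 128, 1992.

[Rog08] J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. **192** (2008), no. 898.

[Sc12] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS **116** (2012).

[We17] J. Weinstein, *$\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ as a geometric fundamental group*, Int. Math. Res. Not. (2017).

[Wi83] J.-P. Wintenberger, *Le corps des normes de certaines extensions infinies de corps locaux; applications*, Ann. Sci. Éc. Norm. Supér. **16** (1983).

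[Yu24] A. Yuan, *Examples of chromatic redshift in algebraic K-theory*, J. Eur. Math. Soc. (2024), arXiv:2111.10837.
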